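\documentclass[pra,aps]{revtex4}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\eps{\varepsilon}
\newcommand\hh{{\mathfrak h}}
\newcommand\kk{{\mathfrak k}}
\newcommand\QQ{{\mathcal Q}}
\newcommand\PP{{\mathcal P}}
\newcommand\RR{{\mathcal R}}
\newcommand\LL{{\mathcal L}}
\newcommand\MM{{\mathcal M}}
\newcommand\bn{{\mathbf n}}
\newcommand\bN{{\mathbf N}}
\newcommand\be{{\mathbf e}}
\newcommand\kf{k_{\rm F}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\begin{document}

\title{Momentum Distribution of the Low Density Fermi Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Belyakov predicted in 1961 that a repulsion of scattering length $a$ changes
the occupation numbers of a dilute Fermi gas by $a^2b(k)$, with an explicit
function $b$. We prove this formula for every ground state of the many-body
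Hamiltonian, in the thermodynamic limit and for any positive, radial potential
of finite range, hard spheres included. The error is small in the $\ell^1$ sense
over the individual momentum modes, outside a shell of arbitrarily small, fixed
relative thickness around the Fermi surface. We also prove the corresponding
formula in 2D, where $1/|\ln(\rho a^2)|$ takes the place of $a$. The proof turns
the Dyson lemma of Lieb, Seiringer and Solovej into an estimate on commutators.
It uses only the leading term of the ground state energy.
\end{abstract}

\maketitle

\section{Introduction}

In the ground state of an ideal Fermi gas the momenta inside the Fermi ball are
occupied and all others are empty. The effect of a short-range repulsion on these
occupation numbers was calculated at low density by Belyakov \cite{Bel}, following
work of Migdal \cite{Mig} and Galitskii \cite{Gal}. The calculation replaces the
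interaction by the pseudopotential $8\pi a\delta(x)$, where $a$ is the scattering
length and $\hbar^2/2m=1$, and treats it as a perturbation.

Let $k_\sigma$ be the Fermi momentum for spin $\sigma$, let $\chi_\sigma$ be the
characteristic function of the ball $|k|\le k_\sigma$, and let
$n_\sigma(k)\in[0,1]$ be the occupation of the momentum $k$. The prediction is
\begin{equation}\label{formula}
|n_\sigma(k)-\chi_\sigma(k)|=a^2b_\sigma(k)+\text{higher order},
\end{equation}
where
\begin{equation}\label{defb}
b_\sigma(k)=\frac1{\pi^4}\sum_{\tau\ne\sigma}\iint
\frac{I_{\sigma\tau}(k,p,p')}{\left(k^2+|p+p'-k|^2-p^2-p'^2\right)^2}\,d^3p\,d^3p'
\end{equation}
and
\[
I_{\sigma\tau}(k,p,p')=
\begin{cases}
\chi_\sigma(p)\,\chi_\tau(p')\,\big(1-\chi_\tau(p+p'-k)\big)&\text{if }|k|>k_\sigma,\\
\big(1-\chi_\sigma(p)\big)\big(1-\chi_\tau(p')\big)\,\chi_\tau(p+p'-k)&\text{if }|k|<k_\sigma.
\end{cases}
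\]
For spin $1/2$ and equal densities the integral is known in closed form
\cite{Bel,SM}. For instance, $b_\sigma(0)=(2-\ln2)\kf^2/\pi^2$, and the two
one-sided limits at the Fermi surface add up to $(4\ln 2)\kf^2/\pi^2$. For large $k$
one has $a^2b_\sigma(k)\sim16\pi^2a^2\rho_\uparrow\rho_\downarrow/k^4$, which is the
low density form of Tan's tail \cite{Tan}.

The bosonic counterpart of (\ref{formula}) is Bogoliubov's formula for the
momentum distribution of the particles outside the condensate. A proof of it for
hard spheres has been announced recently \cite{Bose}. As far as we know,
(\ref{formula}) has not been proved for the ground state with any potential. We
prove it here. The following points describe what was known and where the
difficulties lie.

\begin{itemize}
\item Rigorous work has concentrated on the energy. Lieb, Seiringer and Solovej
\cite{LSS} obtained the term of order $a\rho^2$ for general positive potentials.
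For more regular potentials the error was reduced in \cite{FGHP,Gia}, and the next
(Huang--Yang) term was established by Giacomelli, Hainzl, Nam and Seiringer
\cite{GHNS1,GHNS2}. These methods give upper bounds on the number of excitations.
By \cite[Lemma~5]{LSS} the fraction of particles outside the Fermi ball is
$O((\kf a)^{1/2})$. For square-integrable potentials this is improved to
$O(\kf a)$ in \cite{GHNS2}, and to $O((\kf a)^2)$ if only momenta $|k|>2\kf$ are
counted. None of these bounds identifies $b_\sigma$.

\item The work closest to ours is that of Benedikter, Giacomelli, Lauritsen and
Lill \cite{BGLL}. They obtain Belyakov's formula, averaged over mesoscopic sets of
momenta, for a trial state whose energy is correct to the Huang--Yang order. See
\cite{BL} for a result of the same kind at high density. Our theorem concerns the
ground state itself, and the absolute value of the error is taken before summing
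over $k$.

\item For hard spheres the interaction is not small in any norm. Adding a
particle in a plane wave produces a state of infinite energy, so the usual
equation of motion for the creation operators has no meaning.

\item There is no spectral gap in the thermodynamic limit, and the Fermi sea is
expected to be unstable against pairing \cite{KL}. One should therefore not expect
(\ref{formula}) to hold all the way to the Fermi surface. A true discontinuity of
$n_\sigma$ has been constructed in \cite{FKT} for weakly coupled 2D models whose
asymmetric Fermi surface excludes pairing. We make no claim about a discontinuity.

\item In two dimensions (2D) the small parameter is $1/|\ln(\rho a^2)|$ \cite{LSS};
see \cite{HSS} for an upper bound on the energy to the next order. We prove the
analogue of (\ref{formula}) in this case too.
\end{itemize}

Sections~\ref{mainsect} and~\ref{tailsect} treat three dimensions. The changes
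needed in 2D are collected in Section~\ref{2dsect}.

\section{Model and Main Results}

We consider $N$ fermions with $q\ge2$ spin states on the torus
$\Lambda=(\R/L\Z)^3$ of volume $V=L^3$, with Hamiltonian
\begin{equation}
H=-\sum_{i=1}^N\Delta_i+\sum_{1\le i<j\le N}v(x_i-x_j).
\end{equation}
The potential $v:\R^3\to[0,\infty]$ is measurable and radial, vanishes for
$|x|>R_0$, and is not zero almost everywhere. Its scattering length $a>0$ is
defined by the solution of
\begin{equation}\label{scatt}
-\Delta\varphi+\tfrac12v\varphi=0,\qquad \varphi(x)=1-a/|x|\quad\text{for }|x|\ge R_0 .
\end{equation}
The operator $H$ is defined through its quadratic form $\hh$. The form domain
$\QQ$ consists of the antisymmetric $H^1$ functions with finite potential energy.

The particle numbers $\bN=(N_1,\dots,N_q)$ of the spin states are conserved, and
a ground state is a normalized minimizer $\Psi$ of $\hh$ at given $\bN$. It need
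not be unique or translation invariant. Its momentum distribution is
\[
n_\sigma(k)=\langle\Psi|c^*_{k,\sigma}c_{k,\sigma}|\Psi\rangle,\qquad k\in(2\pi/L)\Z^3,
\]
where $c_{k,\sigma}$ annihilates a particle of spin $\sigma$ in the state
$V^{-1/2}e^{ik\cdot x}$. We write $\rho=N/V$.

\begin{thm}\label{T1}
Fix $v$, a number $0<\delta<1$, and $t_1,\dots,t_q>0$ with $\sum_\sigma t_\sigma=1$.
Take any sequence of ground states with $N\to\infty$, $N_\sigma/N\to t_\sigma$ and
$\rho a^3\to0$, and put $k_\sigma=(6\pi^2t_\sigma\rho)^{1/3}$. Then, for each
$\sigma$,
\begin{equation}\label{main}
\frac1N\sum_{||k|-k_\sigma|\ge\delta k_\sigma}
\Big|\,|n_\sigma(k)-\chi_\sigma(k)|-a^2b_\sigma(k)\Big|=o\big(a^2\rho^{2/3}\big).
\end{equation}
\end{thm}

No relation between $N$ and $\rho$ is assumed. By a diagonal argument,
(\ref{main}) therefore also holds if one first takes the $\limsup$ of the left
side in the thermodynamic limit and then lets $\rho\to0$. The main term
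$N^{-1}\sum a^2b_\sigma(k)$ is of order $a^2\rho^{2/3}$. Hence (\ref{formula}) holds,
with small relative error, for all but a vanishing fraction of the modes in any
region that is bounded and separated from the Fermi surface on the scale $k_\sigma$.

In 2D we make the same assumptions on $v$. The scattering length is defined by
requiring $\varphi(x)$ to be proportional to $\ln(|x|/a)$ for $|x|\ge R_0$
\cite{LY}. The function $b_\sigma$ is given by (\ref{defb}) with integrals over $\R^2$
and with $4/\pi^2$ in place of $1/\pi^4$.

\begin{thm}\label{T2}
In 2D, fix $v$, $\delta$ and $t_\sigma$ as above. Take any sequence of ground states
with $N\to\infty$, $N_\sigma/N\to t_\sigma$ and $\rho a^2\to0$. Put
$k_\sigma=(4\pi t_\sigma\rho)^{1/2}$ and $\lambda=1/|\ln(\rho a^2)|$. Then, for each
$\sigma$,
\begin{equation}
\frac1N\sum_{||k|-k_\sigma|\ge\delta k_\sigma}
\Big|\,|n_\sigma(k)-\chi_\sigma(k)|-\lambda^2b_\sigma(k)\Big|=o(\lambda^2).
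\end{equation}
\end{thm}

We do not obtain a rate of convergence. The shell $||k|-k_\sigma|<\delta k_\sigma$
is not covered, so the asymptotics of the total number of particles outside the
Fermi ball remains open.

From now on the unit of length is chosen so that $\rho=1$. Then $V=N\to\infty$ and
$a\to0$, while $R_0/a$ and the $k_\sigma$ are fixed. Limits and the symbol $o(1)$
refer to this sequence, and all statements are made for its sufficiently late
members. Constants $C$ are independent of $a$ and $L$ and are unchanged by
translations. A variable $x$ stands for a position together with a spin, and
integrals include the sum over spins. A \emph{test function} $g$ is an element of
$C_c^\infty(\R^3)$ times one of the $q$ spin states. We regard it as a function on
$\Lambda$ and write $g_z=g(\cdot-z)$. The operators $c(g)$ and $c^*(g)$ annihilate
and create a particle in the state $g$, and $c^\#$ denotes either of them. Finally,
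$\widehat g(k)=\int g(x)e^{-ik\cdot x}dx$.

\section{Outline of Proof}

Let $K$ be $H$ minus the ground state energy, with the chemical potentials
$k_\sigma^2$ subtracted. Formally,
\[
(K+k^2-k_\sigma^2)\,c_{k,\sigma}\Psi=-[c_{k,\sigma},\textstyle\sum_{i<j}v(x_i-x_j)]\,\Psi .
\]
Since $K$ is essentially nonnegative, this can be solved for $c_{k,\sigma}\Psi$ when
$|k|>k_\sigma$. There is a similar equation for $c^*_{k,\sigma}\Psi$ when
$|k|<k_\sigma$. Such pull-through formulas are a standard way to bound occupation
numbers in quantum field theory; see, e.g., \cite{BFS}. If the right side were $a$
times a bounded local operator acting on $\Psi$, it would suffice to know $K$ and
$\Psi$ to zeroth order.

To arrange this we use the main idea of \cite[Lemma~4]{LSS}, which extends a lemma
of Dyson \cite{Dyson}. There, testing against the scattering solution replaces $v$
by a soft potential. The price is paid by the kinetic energy at high momenta, and
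the Fermi sea is left intact. That lemma is a lower bound on the energy. Our
Lemma~\ref{dyson} is a two-sided version for the commutator of $H$ with a creation
operator. It replaces $v$ by a soft potential with a momentum cutoff, with an error
that is $a$ times a small factor times a \emph{local} kinetic energy.

The second ingredient is a set of {\it a priori} bounds. Lemma~\ref{local} shows
that the local kinetic energy of any state is controlled by $K+1$, uniformly in the
volume; here the low momenta are bounded by the Pauli principle.
Lemma~\ref{sea} shows, as in \cite[Lemma~5]{LSS}, that the ground state is locally
close to the Fermi sea.

In Section~\ref{ssput} we solve the equation in the Fermi sea and transfer the
solution to $\Psi$. The outcome is that $c_{k,\sigma}\Psi$ is close to $a$ times a
cubic operator acting on $\Psi$. (Cubic corrections to $c_{k,\sigma}$ are also the
starting point of \cite{GHNS2}, where they serve to complete a square in the energy.)
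Section~\ref{tailsect} shows that very large momenta do not contribute.

\section{Momenta of the Order of the Fermi Momentum}\label{mainsect}

\subsection{A Dyson lemma for commutators}

We use the following facts about the solution of (\ref{scatt}); see the appendix of
\cite{LY} and \cite[Sect.~IV]{LSS}. It is radial, $0\le\varphi\le1$, the function
$r^2\varphi'(r)$ is nonnegative and nondecreasing, and
$\int(|\nabla\varphi|^2+\frac12v\varphi^2)=4\pi a$. The equation holds weakly against
compactly supported $u\in H^1$ with $\int v|u|^2<\infty$. The monotonicity implies
$\varphi'(r)\le a/r^2$ and $r\varphi'(r)\le1-\varphi(r)\le\min\{1,a/r\}$.

Let $0\le\zeta\le1$ be smooth and radial, equal to $1$ for $|x|\le1/2$ and to $0$ for
$|x|\ge1$. For $4R_0\le\ell\le1$ put
\[
f(x)=1-\zeta(x/\ell)\big(1-\varphi(x)\big).
\]
Then $0\le f\le1$, $f=1$ for $|x|\ge\ell$, and
\begin{equation}\label{fbounds}
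1-f\le\frac a{|x|},\qquad|\nabla f|\le\frac{Ca}{|x|(|x|+a)},\qquad
\int\big(|\nabla f|^2+vf^2\big)\le Ca .
\end{equation}
Moreover, for $u\in H^1$ with $\int v|u|^2<\infty$,
\begin{equation}\label{soft}
\int\big(2\nabla f\cdot\nabla u+vfu\big)=a\int Uu,\qquad
U(x)=2\Delta\frac{\zeta(x/\ell)}{|x|}\quad(x\ne0).
\end{equation}
The soft potential $U$ is smooth, supported in $\ell/2\le|x|\le\ell$, and independent
of $a$. It is of the form $\ell^{-3}U_1(x/\ell)$, and $\int U=8\pi$.

For $X=(x_1,\dots,x_{n-1})$ let $f_j=f(x-x_j)$ and $F(x,X)=\prod_jf_j$. We define a
modified annihilation operator on $n$-particle functions by
\begin{equation}
\big(A(g)\Phi\big)(X)=\sqrt n\int\overline{g(x)}\,F(x,X)\,\Phi(x,X)\,dx ,
\end{equation}
and denote its adjoint by $A^*(g)$. Replacing $F$ by $1$ gives $c(g)$ and $c^*(g)$.

To define the momentum cutoff, fix a smooth radial $\eta\ge0$ supported in
$|x|\le1/2$, with $\int\eta=1$. For $0<s\le1$ let $\eta^\tau_y$ be the test function
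$s^{-3}\eta((\cdot-y)/s)$ with spin $\tau$, and put
\begin{equation}\label{defJ}
J(g)=\sum_\tau\int c^*(\eta^\tau_y)\,c(\eta^\tau_y)\,c\big(U(\cdot-y)g\big)\,d^3y .
\end{equation}
The norm of this operator and of its adjoint $J^*(g)$ is bounded independently of
$a$ and $L$.

For a ball $B$, let $\nu$ be the number of particles in $B$, and for $\alpha\in\R$ let
\begin{equation}
\|\Phi\|_\alpha^2=\int(1+\nu)^{2\alpha}\Big((1+\nu)|\Phi|^2+\sum_{i:\,x_i\in B}|\nabla_i\Phi|^2\Big).
\end{equation}
Norms without a subscript are $L^2$ norms. We abbreviate
$\nabla f_j=(\nabla f)(x-x_j)$ and $U_j=U(x-x_j)$. The symbols $F_j$ and $F_{jl}$
stand for $F$ with the factor $f_j$, respectively $f_jf_l$, omitted.

\begin{lem}\label{dyson}
Let $g$ be a test function, and let $B$ contain all points within distance $3$ of
its support. The operators $A(g)$ and $A^*(g)$ preserve $\QQ$, and the following
holds for all $\alpha\in\R$ and all $\Phi,\Xi\in\QQ$.
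\begin{itemize}
\item[(i)] $\|A^\#(g)\Xi\|_\alpha\le C\|\Xi\|_{\alpha+1}$ and
$\|(A^\#(g)-c^\#(g))\Xi\|\le Ca\ell^{1/2}\|\Xi\|_1$.
\item[(ii)] If $\Phi$ has $n$ particles and $\Xi$ has $n-1$, then
\begin{equation}\label{identity}
\hh\big(\Phi,A^*(g)\Xi\big)-\hh\big(A(g)\Phi,\Xi\big)-\langle\Phi|A^*(-\Delta g)\Xi\rangle
=\sqrt n\int\overline\Phi\,\RR\,dx\,dX,
\end{equation}
where
\[
\RR=\sum_jF_j\big(aU_j\,g\,\Xi-2\nabla f_j\cdot\nabla g\;\Xi+2g\,\nabla f_j\cdot\nabla_j\Xi\big)
-\sum_{j\ne l}F_{jl}\,\nabla f_j\cdot\nabla f_l\;g\,\Xi .
\]
\item[(iii)] The expression (\ref{identity}) differs from
$a\langle\Phi|J^*(g)\Xi\rangle$ by at most
\begin{equation}\label{defeps}
a\,\eps\,\|\Phi\|_{-\alpha}\|\Xi\|_{\alpha+2},\qquad
\eps=C\ell^{1/2}+C_\ell\big(s+a^{1/2}\big).
\end{equation}
\end{itemize}
The constants depend on $g$, $B$ and $\alpha$. Only $C_\ell$ depends on $\ell$, and
none depends on $s$.
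\end{lem}

The proof is in the appendix. Since $\alpha$ is arbitrary, the powers of $\nu$ can
be placed on whichever of the two vectors is known to have bounded moments.

\subsection{A priori bounds}\label{apss}

Let $E(\bn)$ be the ground state energy for the particle numbers $\bn$, let
$|\bn|=\sum_\sigma n_\sigma$, and let $\be_\sigma$ be the unit vectors. We write
$\hh(\Phi)=\hh(\Phi,\Phi)$. If $\Psi$ is a ground state of energy $E$, then
$\hh(u,\Psi)=E\langle u|\Psi\rangle$ for every $u$ of finite energy. This holds even
if $u$ is not antisymmetric, because $\hh$ commutes with permutations. In particular,
for real Lipschitz functions $\Theta$,
\begin{equation}\label{ims}
\hh(\Theta\Psi)-E\|\Theta\Psi\|^2=\int|\nabla\Theta|^2|\Psi|^2 .
\end{equation}

\begin{lem}\label{local}
There is a constant $\mu$ such that $E(\bn+\be_\sigma)\le E(\bn)+\mu$ for
$|\bn|\le2V$. Let $\omega(x)=\frac12e^{-|x-z|}$, where $z\in\Lambda$ and $|x-z|$ is the
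distance on the torus. Then every $\Phi\in\QQ$ with particle numbers $\bn$,
$|\bn|\le2V$, satisfies
\begin{equation}\label{LS}
\sum_i\int\omega(x_i)^2\big(|\Phi|^2+|\nabla_i\Phi|^2\big)\le
C\big(\hh(\Phi)-E(\bn)\|\Phi\|^2+\|\Phi\|^2\big).
\end{equation}
\end{lem}

\begin{proof}
For the first claim we may assume by induction that $E(\bn)<\infty$. Let $\Psi$ be a
corresponding ground state, and fix $r$ so that a ball of radius $3r$ has volume
$1/4$. By averaging, there is a point $z$ such that the expected number of particles
within distance $3r$ of $z$ is at most $1/2$. Let $0\le\theta\le1$ vanish for
$|x-z|\le2r$ and equal $1$ for $|x-z|\ge3r$, with $|\nabla\theta|\le1/r$. For
$\Theta=\prod_i\theta(x_i)$ we have $\|\Theta\Psi\|^2\ge1/2$, and (\ref{ims}) is at
most $1/(2r^2)$. Add to $\Theta\Psi$ a particle in the lowest Dirichlet state of the
ball $|x-z|<r$. It does not interact with the others, since $R_0<r$. This proves the
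claim with $\mu=(1+\pi^2)/r^2$.

For (\ref{LS}) we use the standard localization of many-particle states (see, e.g.,
\cite{Lewin}). Put $\omega'=(1-\omega^2)^{1/2}$, so that
$|\nabla\omega|,|\nabla\omega'|\le\omega$. For each subset $I$ of the particles let
$\Phi_I=\prod_{i\in I}\omega(x_i)\prod_{j\notin I}\omega'(x_j)\,\Phi$. Then
$\sum_I|\Phi_I|^2=|\Phi|^2$, and the IMS formula gives
\[
\hh(\Phi)\ge\sum_I\hh(\Phi_I)-2\sum_i\|\omega(x_i)\Phi\|^2 .
\]
In $\hh(\Phi_I)$ we drop all interactions that involve a particle in $I$. The
function $\Phi_I$ is antisymmetric in the other particles, and by the first claim
their energy is at least $E(\bn)-\mu|I|$. Summing over $I$, we find
\[
\hh(\Phi)-E(\bn)\|\Phi\|^2\ge
\Big\langle\Phi\Big|\sum_i\big[\omega(-\Delta-\mu-2)\omega\big]_i\Big|\Phi\Big\rangle .
\]
Now $-\Delta-\mu-2\ge\frac12(1-\Delta)-(\mu+\frac52)G$, where $G$ is the projection
onto $-\Delta\le2\mu+5$. By the Pauli principle,
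$\sum_i[\omega G\omega]_i\le{\rm Tr}\,\omega G\omega\le C$. Finally,
$\omega(x_i)|\nabla_i\Phi|\le|\nabla_i(\omega(x_i)\Phi)|+\omega(x_i)|\Phi|$, and
(\ref{LS}) follows.
\end{proof}

Let $\rho^{(m)}$ denote the $m$-particle density of $\Psi$, summed over spins and
normalized to have integral $n!/(n-m)!$, where $n=|\bn|$.

\begin{lem}\label{moments}
Let $\Psi$ be a ground state with $|\bn|\le2V$. Then $\|\Psi\|_\alpha\le C$, where $C$
depends only on $\alpha$ and on the radius of $B$. Moreover, $\rho^{(m)}\le C_m$ almost
everywhere.
\end{lem}

\begin{proof}
Let $M=1+\sum_i\omega(x_i)^2$, with $z$ the center of $B$. Then $|\nabla M|^2\le M$.
We apply (\ref{LS}) to $\Phi=M^\alpha\Psi$ and use (\ref{ims}). This gives
\[
\int M^{2\alpha+1}|\Psi|^2+\sum_i\int\omega(x_i)^2|\nabla_i(M^\alpha\Psi)|^2
\le C_\alpha\int M^{2\alpha}|\Psi|^2 .
\]
By induction on $2\alpha=0,1,2,\dots$, both terms on the left are bounded for all
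these $\alpha$. Since $\omega$ is bounded below on $B$, we have $1+\nu\le CM$, and the
first claim follows.

For the second claim we derive a differential inequality of the type introduced in
\cite{HO}. Take $u=\phi(x_1,\dots,x_m)\Psi$ in the eigenvalue equation, where
$\phi\ge0$ is a smooth function of the positions. The remaining $n-m$ particles have
energy at least $E-m\mu$, by Lemma~\ref{local}. Dropping the other positive terms,
we obtain
\[
E\int\phi|\Psi|^2\ge-\frac12\int(\Delta\phi)|\Psi|^2+(E-m\mu)\int\phi|\Psi|^2 .
\]
Thus $-\Delta\rho^{(m)}\le2m\mu\rho^{(m)}$ as distributions. Equivalently,
$e^{t\sqrt{2m\mu}}\rho^{(m)}(X)$ is subharmonic in $(X,t)$. The mean value inequality
bounds $\rho^{(m)}(X)$ by a constant times its integral over the unit ball around $X$.
This integral is at most the expectation of a product of $m$ particle numbers in unit
balls, which is bounded by the first claim and H\"older's inequality.
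\end{proof}

Next we describe the infinite Fermi sea. It is the vacuum $\Omega$ of a Fock space of
particles and holes. In terms of operators with
$\{c_\tau(p),c^*_{\tau'}(p')\}=\delta_{\tau\tau'}\delta(p-p')$, it is annihilated by
$c_\tau(p)$ for $|p|>k_\tau$ and by $c_\tau^*(p)$ for $|p|<k_\tau$. Let $K_0\ge0$ be
the excitation energy, to which each particle or hole contributes $|p^2-k_\tau^2|$, and
let $\Pi$ be the total momentum.

Let $\PP$ be the algebra of polynomials in the $c^\#(g)$, with $g$ test functions. An
element $P$ acts both on this space and, for large $L$, on the Fock space over
$\Lambda$. Its translate $P_z$ is obtained by replacing each $g$ by $g_z$, and
$P_z\Omega=e^{-i\Pi\cdot z}P\Omega$.

\begin{lem}\label{sea}
For a sequence of ground states as in Theorem~\ref{T1},
\begin{equation}\label{kin}
\frac1V\sum_k(1+k^2)\,|n_\sigma(k)-\chi_\sigma(k)|\to0 .
\end{equation}
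Moreover, for every $P\in\PP$,
\begin{equation}\label{wick}
\frac1V\int_\Lambda\langle\Psi|P_z|\Psi\rangle\,d^3z\to\langle\Omega|P|\Omega\rangle .
\end{equation}
\end{lem}

\begin{proof}
By \cite[Theorem~1]{LSS}, the thermodynamic energy density of hard spheres of small
diameter $r$, at the densities $t_\sigma$, is at most $e_0+Cr$, where
$e_0=\frac35\sum_\sigma t_\sigma k_\sigma^2$. Once $R_0\le r$, our energy is at most
that of such hard spheres in a Dirichlet cube of side $L-r$. Hence
$\limsup E(\bN)/V\le e_0$. Since $v\ge0$ and $N_\sigma/V\to t_\sigma$,
\[
\frac1V\sum_{k,\sigma}|k^2-k_\sigma^2|\,|n_\sigma(k)-\chi_\sigma(k)|
=\frac1V\sum_{k,\sigma}(k^2-k_\sigma^2)\big(n_\sigma(k)-\chi_\sigma(k)\big)\to0 .
\]
In a thin shell around the Fermi surface we use $|n_\sigma-\chi_\sigma|\le1$ instead.
This proves (\ref{kin}).

For (\ref{wick}), split each test function in $P$ into its parts with momenta inside
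and outside the Fermi ball, and put $P$ in normal order with respect to the filled
Fermi balls on $\Lambda$. The constant term is made of Riemann sums and converges to
$\langle\Omega|P|\Omega\rangle$. Every other term is a product of uniformly bounded
operators that has an annihilator $d_z$ of a particle or a hole on the far right, or
its adjoint on the far left. For such an operator
\[
\frac1V\int\|d_z\Psi\|^2d^3z\le\frac1V\sum_k|\widehat g(k)|^2|n_\tau(k)-\chi_\tau(k)|\to0 .
\qedhere
\]
\end{proof}

By dominated convergence, (\ref{wick}) also holds for products that contain integrals
of monomials such as (\ref{defJ}).

Now let $\kk$ be the form given, for particle numbers $\bn$, by
\[
\kk(\Phi,\Xi)=\hh(\Phi,\Xi)-\Big(E(\bN)+\sum_\tau k_\tau^2(n_\tau-N_\tau)\Big)\langle\Phi|\Xi\rangle,
\]
and let $K$ be the associated operator. Then $\kk(\Phi,\Psi)=0$ for all $\Phi\in\QQ$.
If $g$ has spin $\tau$, then (\ref{identity}) remains true with $\kk$ in place of $\hh$
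and $(-\Delta-k_\tau^2)g$ in place of $-\Delta g$.

\begin{lem}\label{chem}
For the particle numbers $\bN\pm\be_\sigma$ we have $K\ge-o(1)$, and
\begin{equation}\label{control}
\|\Phi\|_0^2\le C\big(\kk(\Phi)+\|\Phi\|^2\big).
\end{equation}
\end{lem}

\begin{proof}
Let $\Psi'$ be a ground state for $\bN-\be_\sigma$. Lemmas~\ref{moments}
and~\ref{sea} apply to it. Take $\ell=s=1$, a test function $g$ of spin $\sigma$, and
$\Phi_z=A^*(g_z)\Psi'$. By Lemma~\ref{dyson},
\begin{align*}
\big(E(\bN)-E(\bN-\be_\sigma)\big)\|\Phi_z\|^2
&\le\hh\big(\Phi_z,A^*(g_z)\Psi'\big)-\hh\big(A(g_z)\Phi_z,\Psi'\big)\\
&=\langle\Psi'|c(g_z)c^*(-\Delta g_z)|\Psi'\rangle+O(a),
\end{align*}
and $\|\Phi_z\|=\|c^*(g_z)\Psi'\|+O(a)$. Averaging over $z$ and using (\ref{wick}), we
get
\[
\limsup\big(E(\bN)-E(\bN-\be_\sigma)\big)\le
\frac{\int_{|p|>k_\sigma}p^2|\widehat g(p)|^2d^3p}{\int_{|p|>k_\sigma}|\widehat g(p)|^2d^3p}.
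\]
The infimum of the right side over $g$ is $k_\sigma^2$.

Next let $\Psi'$ be a ground state for $\bN+\be_\sigma$, and take
$\Phi_z=A(g_z)\Psi'$. The same argument bounds
$\liminf(E(\bN+\be_\sigma)-E(\bN))$ from below by the corresponding quotient with
integrals over $|p|<k_\sigma$, whose supremum is $k_\sigma^2$. These two bounds say
that $K\ge-o(1)$. Inequality (\ref{control}) now follows from (\ref{LS}).
\end{proof}

For these particle numbers we let $\|\cdot\|_*$ be the norm dual to
$(\kk(\Phi)+\|\Phi\|^2)^{1/2}$. It is a Hilbert space norm. A vector in Fock space
defines a functional on $\QQ$ through the inner product, and its $*$-norm is at most
twice its $L^2$ norm. Equations involving $K$ are understood in this dual space.

The last bound says that $K$ acts on local excitations of $\Psi$ like the free
Hamiltonian. Let $\LL$ be the derivation of $\PP$ given, for $g$ of spin $\tau$, by
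\[
\LL c^*(g)=c^*\big((-\Delta-k_\tau^2)g\big),\qquad\LL c(g)=-c\big((-\Delta-k_\tau^2)g\big).
\]
Then $(\LL P)\Omega=K_0P\Omega$. Given $P\in\PP$, written in a fixed way as a sum of
monomials, let $\widetilde P$ be obtained by replacing every $c^\#$ by $A^\#$ with
$\ell=1$.

\begin{lem}\label{poly}
Suppose that all monomials of $P$ change the particle numbers by $\be_\sigma$, or all
by $-\be_\sigma$. Then, uniformly in $z$,
\[
\|(\widetilde P_z-P_z)\Psi\|+\|K\widetilde P_z\Psi-(\LL P)_z\Psi\|_*\le C_Pa .
\]
\end{lem}

\begin{proof}
We may take $z=0$ and $\widetilde P=A_1\cdots A_m$, where $A_i=A^\#(g_i)$. Choose $B$
large enough for all the $g_i$. By Lemmas~\ref{dyson}(i) and~\ref{moments}, the
vectors $\Xi_i=A_{i+1}\cdots A_m\Psi$ are bounded in every norm $\|\cdot\|_\alpha$.
Replacing the factors $A_i$ by the bounded operators $c^\#(g_i)$ one at a time, from
left to right, gives the bound on the first term.

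For the second term let $\Phi\in\QQ$ and $\Phi_i=A_{i-1}^*\cdots A_1^*\Phi$, so that
$\|\Phi_i\|_{-m}\le C\|\Phi\|_0$. Since $\kk(\Phi_{m+1},\Psi)=0$,
\[
\kk(\Phi,\widetilde P\Psi)=\sum_{i=1}^m\big[\kk(\Phi_i,A_i\Xi_i)-\kk(A_i^*\Phi_i,\Xi_i)\big].
\]
To each bracket we apply Lemma~\ref{dyson}(ii) and (iii), or their complex conjugates,
with $s=1$. The error is at most $Ca\|\Phi_i\|_{-m}\|\Xi_i\|_{m+2}$. The term with $J$
obeys the same bound, because $J^\#(g_i)$ is bounded and changes $\nu$ by exactly one.
The remaining terms add up to $\langle\Phi|\widetilde{\LL P}\,\Psi\rangle$. We remove
the tilde by the first part of the proof and use (\ref{control}).
\end{proof}

\subsection{Putting it together}\label{ssput}

Fix $\sigma$ and a large number $\kappa$. Let $S$ be one of the two sets
\[
\{(1+\delta)k_\sigma\le|k|\le\kappa\}\quad\text{(upper signs below)},\qquad
\{|k|\le(1-\delta)k_\sigma\}\quad\text{(lower signs)}.
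\]
On $S$ the function $\xi(k)=\pm(k^2-k_\sigma^2)$ is bounded and bounded below by a
positive constant, and $b_\sigma$ is continuous by dominated convergence. We are going
to show that
\begin{equation}\label{goal}
\frac1V\sum_{k\in S}\Big|a^{-2}|n_\sigma(k)-\chi_\sigma(k)|-b_\sigma(k)\Big|\to0 .
\end{equation}

Fix a real, even test function $g$ of spin $\sigma$ with $\widehat g>0$ on $S$, and put
\[
(O,D,Y)=\big(c(g),A(g),-J(g)\big)\qquad\text{or}\qquad(O,D,Y)=\big(c^*(g),A^*(g),J^*(g)\big)
\]
in the first and second case, respectively. For a family $Z_z$ of translates write
\[
\widehat Z_k=V^{-1/2}\int_\Lambda e^{-ik\cdot z}Z_z\,d^3z,\qquad
[Z]^2=\frac1V\sum_{k\in S}\|\widehat Z_k\Psi\|^2 .
\]
By Parseval's identity, $[Z]\le\sup_z\|Z_z\Psi\|$. For $k\in S$,
\begin{equation}\label{occ}
\|\widehat O_k\Psi\|^2=\widehat g(k)^2\,|n_\sigma(\pm k)-\chi_\sigma(k)| .
\end{equation}

If $Z$ is an element of $\PP$, or the sum of such an element and $Y$, then (\ref{wick})
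gives, for every $w\in\R^3$,
\[
\frac1V\sum_ke^{ik\cdot w}\|\widehat Z_k\Psi\|^2
=\frac1V\int\langle Z_z\Psi|Z_{z+w}\Psi\rangle\,d^3z\to\langle Z\Omega|e^{-i\Pi\cdot w}Z\Omega\rangle .
\]
By L\'evy's continuity theorem, the measures
$V^{-1}\sum_k\|\widehat Z_k\Psi\|^2\delta_k$ converge weakly to the spectral measure of
$-\Pi$ in the vector $Z\Omega$. Since $S$ is closed and symmetric,
\begin{equation}\label{levy}
\limsup\,[Z]\le\|1_S(\Pi)Z\Omega\| .
\end{equation}

\emph{The equation for the ground state.} We apply Lemma~\ref{dyson}(ii) and (iii) with
$\Psi$ as one of the two vectors. If $\Xi=\Psi$ we take $\alpha=0$, and if $\Phi=\Psi$
we take $\alpha=-2$. By Lemma~\ref{moments} and (\ref{control}),
\[
\big(K\pm(-\Delta_z-k_\sigma^2)\big)D_z\Psi=aY_z\Psi+R_z,\qquad\|R_z\|_*\le Ca\eps .
\]
Let $P\in\PP$ change the particle numbers in the same way as $O$, and define
$\MM P\in\PP$ by
\[
(\MM P)_z=(\LL P)_z\pm(-\Delta_z-k_\sigma^2)P_z .
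\]
We take Fourier transforms in $z$ and use Lemma~\ref{poly}. For $k\in S$ this gives
\[
\big(K+\xi(k)\big)\Big(a^{-1}\widehat D_k-\widehat{\widetilde P}_k\Big)\Psi
=\widehat{(Y-\MM P)}_k\Psi+R'_k,\qquad
\Big(\frac1V\sum_{k\in S}\|R'_k\|_*^2\Big)^{1/2}\le C\eps+C_Pa .
\]
By Lemma~\ref{chem}, $K+\xi(k)$ is at least a fixed positive multiple of $K+1$. Hence
$[a^{-1}D-\widetilde P]\le C[Y-\MM P]+C\eps+C_Pa$. We also know that
$[D-O]\le Ca\ell^{1/2}$ and $[\widetilde P-P]\le C_Pa$. With (\ref{levy}) we arrive at
\begin{equation}\label{compare}
\limsup\,[a^{-1}O-P]\le C\ell^{1/2}+C_\ell s+
C\big\|1_S(\Pi)\big(Y\Omega-(K_0+\xi(\Pi))P\Omega\big)\big\| .
\end{equation}
The constants are independent of $P$ and $s$, and $C$ is independent of $\ell$.

\emph{The solution in the Fermi sea.} The last term in (\ref{compare}) suggests that
$P\Omega$ should be close to
\[
\psi_{\ell,s}=\big(K_0+\xi(\Pi)\big)^{-1}1_S(\Pi)\,Y\Omega .
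\]
In momentum space, with $k=p+p'-p''$,
\[
J(g)=(2\pi)^{-9/2}\sum_\tau\iiint\widehat g(k)\,\widehat U(p'-p'')\,
\widehat\eta(sp')\,\widehat\eta(sp'')\;c^*_\tau(p'')\,c_\tau(p')\,c_\sigma(p)\,d^3p\,d^3p'\,d^3p'' .
\]
The vector $Y\Omega$ has one part with a single excitation and one with three. The
single excitation is a hole of spin $\sigma$ in the first case and a particle of spin
$\sigma$ in the second, so it is removed by $1_S(\Pi)$. In the other part the momenta
are restricted by $I_{\sigma\tau}(k,p,p')=1$. There $K_0+\xi(\Pi)$ acts as
multiplication by
\[
\pm\big(k^2+p''^2-p^2-p'^2\big).
\]
This is at least a positive constant times $1+p^2$, and $k$ and $p''$ range over a
bounded set.

The factor $\widehat U\,\widehat\eta\,\widehat\eta$ is uniformly bounded and tends to
$8\pi$ pointwise as $\ell,s\to0$. By dominated convergence, $\psi_{\ell,s}$ converges
in norm to a vector $\psi$. In the limit the term $\tau=\sigma$ vanishes, since its
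kernel becomes symmetric in $p$ and $p'$. The terms with different $\tau$ are
orthogonal. Because $(8\pi)^2(2\pi)^{-6}=\pi^{-4}$, the spectral measure of $-\Pi$ in
$\psi$ is
\begin{equation}\label{measure}
1_S(k)\,\widehat g(k)^2\,b_\sigma(k)\,\frac{d^3k}{(2\pi)^3}.
\end{equation}

Given $0<\gamma<1$, choose first $\ell$ and then $s$ so small that
$C\ell^{1/2}+C_\ell s\le\gamma$ in (\ref{compare}) and $\|\psi_{\ell,s}-\psi\|\le\gamma$.
Then choose a cubic $P$ with
\begin{equation}\label{choice}
\|(K_0+1)(P\Omega-\psi_{\ell,s})\|\le\gamma,\qquad\|P^*\Omega\|\le\gamma .
\end{equation}
Such a $P$ exists for the following reason. The vector $\psi_{\ell,s}$ lies in the
domain of $K_0$. It can be approximated in the graph norm by $P'\Omega$, where $P'$ is a
finite sum of products of three creation operators of particles or holes, with the
correct total charges. Their wave functions can be taken smooth and compactly supported
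in momentum space, away from the Fermi surfaces. Note that $P'^*\Omega=0$. Each factor
of $P'$ is of the form $c^\#(\phi)$ with $\phi$ a Schwartz function. Approximating each
$\phi$ by test functions in $H^2$ approximates both $P'$ and $\LL P'$ in operator norm,
and this gives (\ref{choice}).

With this choice, (\ref{compare}) and (\ref{levy}) yield
$\limsup[a^{-1}O-P]\le C\gamma$ and $\limsup[P]\le C$. The Schwarz inequality then
implies
\begin{equation}\label{step1}
\limsup\frac1V\sum_{k\in S}\Big|a^{-2}\|\widehat O_k\Psi\|^2-\|\widehat P_k\Psi\|^2\Big|\le C\gamma .
\end{equation}

\emph{Individual modes.} It remains to find $\|\widehat P_k\Psi\|^2$ without averaging
over $k$. We write
\[
\|\widehat P_k\Psi\|^2=\langle\Psi|\{(\widehat P_k)^*,\widehat P_k\}|\Psi\rangle-\|(\widehat P_k)^*\Psi\|^2 .
\]
By (\ref{wick}), $V^{-1}\sum_k\|(\widehat P_k)^*\Psi\|^2\to\|P^*\Omega\|^2\le\gamma^2$.
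Since $P$ is odd and its test functions have compact support,
$\{P_z^*,P_{z+w}\}=0$ for $|w|$ larger than a constant. Therefore (\ref{wick}) shows
that the anticommutator term converges, uniformly in $k$, to the continuous function
\[
T(k)=\int e^{-ik\cdot w}\,\langle\Omega|\{P^*,P_w\}|\Omega\rangle\,d^3w .
\]

The measure $(2\pi)^{-3}T(k)d^3k$ is the sum of the spectral measure of $-\Pi$ in
$P\Omega$ and a positive measure of total mass $\|P^*\Omega\|^2$. The former differs from
(\ref{measure}) in total variation by at most
$\|P\Omega-\psi\|(\|P\Omega\|+\|\psi\|)\le C\gamma$. Hence
$\int_S|T-\widehat g^2b_\sigma|\le C\gamma$. The integrand is continuous, so its Riemann
sums converge, and
\begin{equation}\label{step2}
\limsup\frac1V\sum_{k\in S}\Big|\|\widehat P_k\Psi\|^2-\widehat g(k)^2b_\sigma(k)\Big|\le C\gamma .
\end{equation}

We combine (\ref{occ}), (\ref{step1}) and (\ref{step2}). The functions $\widehat g$ and
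$b_\sigma$ are even, $\widehat g$ is bounded below on $S$, and $\gamma$ is arbitrary.
This proves (\ref{goal}).

\section{Upper Bound for Large Momenta}\label{tailsect}

For large $k$ we have $b_\sigma(k)\le C|k|^{-4}$. In view of (\ref{goal}), the following
lemma completes the proof of Theorem~\ref{T1} when we let $\kappa\to\infty$.

\begin{lem}\label{tail}
There is a constant $C$ such that, for all $\kappa\ge2+2k_\sigma$,
\[
\limsup\frac1{a^2V}\sum_{|k|\ge\kappa}n_\sigma(k)\le\frac C\kappa .
\]
\end{lem}

\begin{proof}
Let $4R_0\le h\le1/\kappa$. We use the identity (\ref{identity}) with $\Phi=\Psi$,
$\ell=h$, and the test function $g(x)=\eta(x/h)$ of spin $\sigma$. In this proof the
constants are independent of $h$. We have
\[
|\RR|\le C\,1_{|x|<h}\Big(W|\Xi|+\sum_j|\nabla f_j||\nabla_j\Xi|\Big),\qquad
W=\sum_j\big(a|U_j|+h^{-1}|\nabla f_j|\big)+\sum_{j\ne l}|\nabla f_j||\nabla f_l| .
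\]
Let $\nu'$ be the number of $x_j$ with $|x_j|<2h$. Only these particles contribute. By
(\ref{fbounds}), $\int|\nabla f|\le Cah$ and $\int|\nabla f|^2\le Ca$, and also
$\int|U|\le C$. Therefore
\[
\int_{|x|<h}W\,dx\le Ca\nu'^2,\qquad
N\int_{|x|<h}\nu'^2\,W\,|\Psi|^2\,dx\,dX\le Cah^3 .
\]
The second bound follows by expanding in the densities $\rho^{(m)}$, $m\le5$, which are
bounded by Lemma~\ref{moments}. The Schwarz inequality now gives
\begin{equation}\label{t1}
\sqrt N\int_{|x|<h}|\Psi|\,W\,|\Xi|\le Cah^{3/2}\|\Xi\| .
\end{equation}
Similarly, with $B$ the ball of radius $4$ around the origin,
\begin{align}
\sqrt N\int_{|x|<h}|\Psi|\sum_j|\nabla f_j||\nabla_j\Xi|
&\le\Big(N\int_{|x|<h}\sum_j|\nabla f_j||\Psi|^2\Big)^{1/2}(Cah)^{1/2}\|\Xi\|_0\nonumber\\
&\le Cah^{5/2}\|\Xi\|_0 .\label{t2}
\end{align}
The same bounds hold for all translates of $g$.

Put $D=A(g)$ and $O=c(g)$. By (\ref{t1}), (\ref{t2}) and (\ref{control}), the functional
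$(K-\Delta_z-k_\sigma^2)D_z\Psi$ has norm at most $Cah^{5/2}$ in the dual of the form
norm of $K+h^{-2}$. For $1/h\le|k|\le2/h$ the operator $K+k^2-k_\sigma^2$ is at least a
fixed positive multiple of $K+h^{-2}$, and $K+h^{-2}\ge h^{-2}/2$. Parseval's identity
thus yields
\[
\frac1V\sum_{1/h\le|k|\le2/h}\|\widehat D_k\Psi\|^2\le Ca^2h^7 .
\]

Next, $1-F\le\sum_j(1-f_j)$ and $\int(1-f)\le Cah^2$. The argument for (\ref{t1}), with
$\sum_j(1-f_j)$ in place of $W$, gives $\|(D_z-O_z)\Psi\|^2\le Ca^2h^7$. Finally,
$\widehat g(k)\ge h^3\cos1$ for $|k|\le2/h$. Altogether,
\begin{equation}\label{shell}
\frac1V\sum_{1/h\le|k|\le2/h}n_\sigma(k)\le Ca^2h .
\end{equation}

We sum (\ref{shell}) over $h=2^{-j}/\kappa\ge4R_0$, $j=0,1,\dots$, and obtain at most
$Ca^2/\kappa$. The momenta not yet counted satisfy $|k|\ge1/(4R_0)$. By (\ref{kin}) their
contribution is $o(R_0^2)=o(a^2)$.
\end{proof}

\section{The Two-Dimensional Gas}\label{2dsect}

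The dimension enters the proof through the scattering solution, the Sobolev exponents
and the powers of $h$. We go through these points in turn, again with $\rho=1$.

Put $\lambda_\ell=1/\ln(\ell^2/a^2)$, and normalize the scattering solution by
$\varphi=1$ at $|x|=\ell$. According to the appendix of \cite{LY},
$\varphi=1-2\lambda_\ell\ln(\ell/|x|)$ for $R_0\le|x|\le\ell$. Moreover, $\varphi\ge0$,
the function $r\varphi'(r)$ is nonnegative and nondecreasing, and
$\int_{|x|<\ell}(|\nabla\varphi|^2+\frac12v\varphi^2)=4\pi\lambda_\ell$. With $f$ defined
as before, (\ref{fbounds}) is replaced, for $|x|\le\ell$, by
\[
1-f\le2\lambda_\ell\ln\frac\ell{|x|},\qquad|\nabla f|\le\frac{C\lambda_\ell}{|x|},\qquad
\int\big(|\nabla f|^2+vf^2\big)\le C\lambda_\ell .
\]
Equation (\ref{soft}) holds with $\lambda_\ell$ in place of $a$ and with
$U=4\Delta\big(\zeta(x/\ell)\ln(\ell/|x|)\big)$ for $x\ne0$. This function is of the form
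$\ell^{-2}U_1(x/\ell)$, and again $\int U=8\pi$.

Lemma~\ref{dyson} holds with $\lambda_\ell$ in place of $a$, as shown at the end of the
appendix. For fixed $\ell$ we have $\lambda_\ell/\lambda\to1$.

The proofs in Section~\ref{apss} need no change, apart from the values of the constants.
In Lemma~\ref{sea} we use \cite[Theorem~2]{LSS}, by which the energy density of hard
discs of small diameter $r$ exceeds that of the ideal gas by at most $C/|\ln r|$.

In Section~\ref{ssput} the prefactor of $J(g)$ becomes $(2\pi)^{-3}$. This leads to the
constant $(8\pi)^2(2\pi)^{-4}=4/\pi^2$ in $b_\sigma$. We obtain (\ref{goal}) with $\lambda$
in place of $a$.

In Section~\ref{tailsect} we restrict to $h\ge\lambda$. Then $h\ge4R_0$ and
$\lambda_h\le2\lambda$. The bounds used there read
\[
\int|\nabla f|\le C\lambda h,\qquad\int|\nabla f|^2\le C\lambda,\qquad\int(1-f)\le C\lambda h^2 .
\]
The volume of the set $|x|<h$ and the lower bound on $\widehat g$ are now of order $h^2$.
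The right side of (\ref{shell}) therefore becomes $C\lambda^2h^2$, and the sum over the
shells is at most $C\lambda^2/\kappa^2$. The remaining momenta satisfy
$|k|\ge1/\lambda$ and contribute $o(\lambda^2)$ by (\ref{kin}). This proves
Theorem~\ref{T2}.

\appendix
\section{Proof of Lemma~\ref{dyson}}

Here $\Phi=\Phi(x,X)$ has $n$ particles, $\Xi=\Xi(X)$ has $n-1$, and $\nu$ counts the
particles of $X$ in $B$. For $x\in B$ the total number in $B$ is $\nu+1$, which changes the
weights only by bounded factors. For $x$ in the support of $g$, a factor $f_j$ differs
from $1$ only if $x_j\in B$. By the symmetry of $|\Phi|^2$,
\begin{equation}\label{sym}
n\int(1+\nu)^{2\beta}\|\Phi(\cdot,X)\|_{L^2(B)}^2\,dX\le C\|(1+\nu)^{\beta+1/2}\Phi\|^2,
\qquad
n\int(1+\nu)^{2\beta}\|\Phi(\cdot,X)\|_{H^1(B)}^2\,dX\le C\|\Phi\|_\beta^2 .
\end{equation}

\emph{Part (i).} The function $A^*(g)\Xi$ is $n^{-1/2}$ times an alternating sum of $n$
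permuted copies of $u=gF\Xi$. At each configuration, the number of copies that do not
vanish is at most the number of particles in $B$. The Schwarz inequality gives
\[
\|A^*(g)\Xi\|_\alpha^2\le C\int(1+\nu)^{2\alpha+1}
\Big((1+\nu)|u|^2+|\nabla_xu|^2+\sum_{x_j\in B}|\nabla_ju|^2\Big)dx\,dX .
\]
We have $|\nabla_xF|^2\le\nu\sum_j|\nabla f_j|^2$, $|\nabla_jF|\le|\nabla f_j|$ and
$\int|\nabla f|^2\le C$. Integrating over $x$, we obtain the bound $C\|\Xi\|_{\alpha+1}^2$.

For $A(g)$, the Schwarz inequality in $x$ gives
\[
|A(g)\Phi|^2\le Cn\int_B|\Phi|^2dx,\qquad
|\nabla_jA(g)\Phi|^2\le Cn\int_B\big(|\Phi|^2+|\nabla_j\Phi|^2\big)dx .
\]
By symmetry, $n\int_Bdx$ amounts to one more factor of the particle number in $B$. Hence
$\|A(g)\Phi\|_\alpha\le C\|\Phi\|_{\alpha+1}$. The same estimates apply to the gradients of
the particles outside $B$. Together with $\int vf^2<\infty$ they show that both operators
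are bounded in the form norm, for fixed $n$ and $L$.

Finally, $1-F\le\sum_j(1-f_j)$ and $\|1-f\|_{L^2}\le Ca\ell^{1/2}$, so that
\[
|\langle\Phi|(A^*(g)-c^*(g))\Xi\rangle|\le
Ca\ell^{1/2}\sqrt n\int\|\Phi(\cdot,X)\|_{L^2(B)}\;\nu\,|\Xi(X)|\,dX .
\]
The first inequality in (\ref{sym}), with $\beta=-1/2$ and with $\beta=1$, gives the
remaining claim for $A^*$ and for $A$, respectively.

\emph{Part (ii).} Suppose first that $\Phi$ and $\Xi$ are bounded. Since $\Phi$ is
antisymmetric, $\hh(\Phi,A^*(g)\Xi)=\sqrt n\,\hh(\Phi,gF\Xi)$. When we subtract
$\hh(A(g)\Phi,\Xi)$, the interactions among the particles of $X$ cancel. Using
$\nabla_xF=\sum_jF_j\nabla f_j$ and $\nabla_jF=-F_j\nabla f_j$, we find that the
difference equals $\sqrt n$ times
\begin{align}
&\int F\,\Xi\,\nabla g\cdot\nabla_x\overline\Phi
+\sum_j\int F_j\,g\,\overline\Phi\,\nabla f_j\cdot\nabla_j\Xi\nonumber\\
&\quad+\sum_j\int F_j\,g\,\Xi\,\Big(\nabla f_j\cdot(\nabla_x-\nabla_j)\overline\Phi
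+v(x-x_j)f_j\overline\Phi\Big).\label{three}
\end{align}
Integration by parts turns the first term into
\[
\int\overline\Phi\,\Xi\,\Big(-F\Delta g-\sum_jF_j\nabla f_j\cdot\nabla g\Big).
\]

In the last term of (\ref{three}), $\nabla_x-\nabla_j$ is twice the gradient with respect
to $x-x_j$ at fixed $x+x_j$. We apply (\ref{soft}) in this variable to
$u=F_jg\,\Xi\,\overline\Phi$. This is allowed, since $u$ is a product of bounded $H^1$
functions and $|u|\le C|\Phi|$. The $j$-th summand becomes
\[
\int\overline\Phi\,\Big(aU_jF_j\,g\,\Xi-\nabla f_j\cdot
\Big[F_j\,\Xi\,\nabla g-F_j\,g\,\nabla_j\Xi+g\,\Xi\sum_{l\ne j}F_{jl}\nabla f_l\Big]\Big).
\]
Adding the three contributions gives (\ref{identity}).

Bounded functions are dense in $\QQ$, by truncation. The left side of (\ref{identity}) is
continuous in the form norm by part (i), and the right side by the estimates below. Hence
the identity holds on all of $\QQ$.

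\emph{Part (iii).} Write $\RR=a\sum_jU_jg\,\Xi+\RR'$. From (\ref{fbounds}) we get, for the
norms in the variable $x$,
\begin{equation}\label{lp}
\|\nabla f\|_{L^{6/5}}\le Ca\ell^{1/2},\qquad\|1-f\|_{L^{6/5}}\le Ca,\qquad
\big\||\nabla f_j||\nabla f_l|\big\|_{L^{6/5}}\le\frac{Ca^{3/2}}{|x_j-x_l|}.
\end{equation}
The last bound follows from $|\nabla f|\le Ca^{3/4}|x|^{-7/4}$ by scaling. Since
$1-F_j\le\sum_{l\ne j}(1-f_l)$, we obtain for every $X$
\[
\|\RR'(\cdot,X)\|_{L^{6/5}}\le Ca\ell^{1/2}\sum_j\big(|\Xi|+|\nabla_j\Xi|\big)
+C_\ell\,a^{3/2}\sum_{j\ne l}\Big(1+\frac1{|x_j-x_l|}\Big)|\Xi| ,
\]
where the sums run over the particles in $B$.

We square this and apply Hardy's inequality
$\int_B|x-y|^{-2}|u(x)|^2dx\le C\|u\|_{H^1(B)}^2$ in the variable $x_j$. Note that $\nu$ is
constant while $x_j$ varies in $B$. The result is
\[
\Big(\int(1+\nu)^{2\alpha}\|\RR'(\cdot,X)\|_{L^{6/5}}^2\,dX\Big)^{1/2}
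\le\big(Ca\ell^{1/2}+C_\ell a^{3/2}\big)\|\Xi\|_{\alpha+2}.
\]
H\"older's inequality in $x$, the embedding $H^1(B)\subset L^6(B)$ and (\ref{sym}) with
$\beta=-\alpha$ now show that $\sqrt n\int|\Phi\,\RR'|$ obeys the bound (\ref{defeps}).

It remains to insert the momentum cutoff. Let $\Gamma$ be convolution with
$s^{-3}\eta(\cdot/s)$, and let $\Gamma_j$ be this operator in the variable $x_j$. By
(\ref{defJ}),
\[
\langle\Phi|J^*(g)\Xi\rangle=\sqrt n\int\overline\Phi\,g\sum_j\Gamma_jU_j\Gamma_j\Xi .
\]
Fix $x$ in the support of $g$, and let $u$ be a function of $x_j$. Then
\[
(U_j-\Gamma U_j\Gamma)u=(1-\Gamma)U_ju+\Gamma U_j(1-\Gamma)u
\]
is supported in $B$, and its $L^2$ norm is at most $C_\ell s\|u\|_{H^1(B)}$. By the Schwarz
inequality and (\ref{sym}), replacing $aU_j$ by $a\Gamma_jU_j\Gamma_j$ for all $j$ costs at
most $C_\ell as\|\Phi\|_{-\alpha}\|\Xi\|_{\alpha+1}$. This proves (iii).

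In 2D, parts (i) and (ii) are proved in the same way, using
$\|1-f\|_{L^2}\le C\lambda_\ell\ell$. In part (iii) we replace (\ref{lp}) by
\[
\|\nabla f\|_{L^{4/3}}\le C\lambda_\ell\ell^{1/2},\qquad\|1-f\|_{L^{4/3}}\le C\lambda_\ell,\qquad
\big\||\nabla f_j||\nabla f_l|\big\|_{L^{4/3}}\le\frac{C\lambda_\ell^2}{|x_j-x_l|^{1/2}}.
\]
We then use the embedding $H^1(B)\subset L^4(B)$ and, in place of Hardy's inequality, the
bound $\int_B|x-y|^{-1}|u(x)|^2dx\le C\|u\|_{H^1(B)}^2$. This gives (\ref{defeps}) with
$\lambda_\ell$ in place of $a$.

\end{document}
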